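\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\hx}{\hat x}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Attaining Capacity in Polynomial Time\\ with an Error Exponent Quadratic in the Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on every discrete memoryless channel one can transmit at rate $C-\eps$ with error probability at most $e^{-c\eps^2N}$, as soon as the length $N$ exceeds a fixed power of $1/\eps$. Encoding and decoding take time bounded by a fixed power of $N$. Neither $c$ nor the two powers depend on $\eps$. For channels of positive dispersion the order $\eps^2N$ is optimal. Earlier constructions for general channels either need time exponential in $1/\eps^2$ or fall short of this order. Our codes are Gaussian superpositions of biased bits. The biases are chosen so that the two transfer curves of an iterative decoder match exactly, and the decoder recalibrates itself at every round on a small set of pilots.
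\end{abstract}

\section{Introduction}

\paragraph{The error probability close to capacity.}
Let $W$ be a discrete memoryless channel of capacity $C$. At rate $C-\eps$ and length $N$, a random code has error probability $e^{-\Omega(\eps^2N)}$. If the dispersion $V_W$ is positive, the best possible exponent is asymptotic to $\eps^2N/(2V_W)$ \cite{AW}. How much of this survives when the decoder has to be efficient?

M\'arquez-Corbella and Tillich \cite{MT} obtained an error probability $e^{-K(\eps)N}$ on cyclic-symmetric channels with a prime input alphabet. They use iterated $(U|U+V)$ constructions of algebraic geometry codes with Koetter--Vardy decoding. Their function $K$ is unspecified, and they single out a quadratic dependence on $\eps$ as the goal.

Two lines of work come close to this goal. Multilevel concatenation reaches the Blokh--Zyablov exponent, which has order $\eps^2$, in time linear in $N$ \cite{BZ,WL}. However, its inner codes have length at least of order $\eps^{-2}$ and are decoded exhaustively, so the running time is exponential in $\eps^{-2}$. Polar codes have complexity polynomial in $1/\eps$ \cite{GX,HAU}, and their error probability has been improved repeatedly \cite{BGS,GRY}. The strongest result we know is due to Wang and Duursma \cite{WD}. They obtain gap $N^{-\rho}$ and error probability $\exp(-N^{\pi})$ in time $O(N\log N)$ whenever $\pi+2\rho<1$. This misses $\eps^2N$ by a power of $N$.

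We obtain the optimal order together with polynomial complexity. For every $W$ there is $c>0$ such that, for all $\eps$ and all $N\ge(c\eps)^{-20}$, the error probability $e^{-c\eps^2N}$ is achieved in time $N^{O(1)}$ (Theorem~\ref{th:main}). On erasure channels this follows from Gaussian elimination. To our knowledge it is new already for the binary symmetric channel. We do not reach lengths of order $\eps^{-2}$, nor the constant $1/(2V_W)$.

\paragraph{Matching two curves exactly.}
Our codes are relatives of the sparse superposition codes of Joseph and Barron \cite{JB}, and our decoder is a variant of generalized approximate message passing \cite{Ra}. Such codes attain capacity with power allocation or spatial coupling \cite{JB,RV,BDM,RHV}. In the known bounds the gap decreases only logarithmically with the size of the dictionary.

An iterative decoder loses no rate when its two transfer curves coincide. This principle underlies the soliton distribution for erasures \cite{Lu,AKB}, and it is known for message passing provided that a matched code is available \cite{LLMP}. We give an exact match with components of constant entropy. The key is a population of bits whose log-odds $\lambda$ have intensity proportional to $\cosh(\lambda/2)$. A Gaussian observation preserves this shape and only thins the population, as if its bits were being recovered from erasures. This is an instance of the classical invariance of exponential intensities under independent shifts \cite{Li,RA}.

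With matched curves the decoder is only marginally stable, and errors could accumulate over its $O(1/\eps)$ rounds. We prevent this by fitting its coefficients afresh at each round. The analysis uses the Gaussian conditioning technique \cite{Bo,BM}, in the Gram--Schmidt form found in \cite{JB,BC,LW}, and the Hellinger bound for maximum likelihood \cite{WS}.

\medskip\noindent{\bf Notation.}
\begin{itemize}
\item Logarithms are natural and rates are in nats.
\item $O(\cdot)$, $\lesssim$ and $\asymp$ hide absolute constants, except in Section~\ref{sec:main}, where they may depend on $W$.
\item $P_V$ is the orthogonal projection on a subspace $V$.
\item We use $f(s)=-\log(1-e^{-s})=\sum_{k\ge1}e^{-ks}/k$ and $m(s)=(1+s^{-3/4})e^{-s/4}$. Both decrease, $f$ is convex, and $f(f(s))=s$. Considering $s\le1$ and $s\ge1$ separately gives
\begin{equation}\label{eq:fm}
\min(1,f(s))\asymp e^{-s},\qquad m(s)\,|f'(f(s))|=m(s)(e^s-1)\asymp m(f(s)).
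\end{equation}
\end{itemize}

\section{The code construction and the link with phase channels}

\noindent{\bf Phase channels.}
We first split $W$ into simple layers, as in multilevel coding \cite{IH}.

\begin{definition}[phase channel]
A phase channel has input $\theta\in\mathbb R/2\pi\mathbb Z$, and its output $o$ has law $(1+h(o)\cos\theta)\,p(do)$. Here $p$ is a probability measure, $|h|\le1/2$ and $\int h\,dp=0$. Its information $I$ is the mutual information for uniform $\theta$.
\end{definition}

Let $W$ have $q$ inputs, and let $x_1,x_2,\dots$ run cyclically through them. Let $\mu_0$ be a capacity-achieving input law. For independent uniform phases $\theta_1,\theta_2,\dots$, put
\[
\mu_k(x)=\mu_{k-1}(x)\bigl(1+g_k(x)\cos\theta_k\bigr),\qquad g_k(x)=\tfrac12\bigl(\mathbf 1_{x=x_k}-\mu_{k-1}(x_k)\bigr).
\]
Fix $L$, draw the input $X$ from $\mu_L$, and let $Y$ be the output of $W$.

\begin{lemma}\label{lem:layers}
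For $k\le L$, the channel $\theta_k\mapsto(\theta_1,\dots,\theta_{k-1},Y)$ is a phase channel. Its information $I_k$ satisfies
\[
I_k\le q\,(95/96)^{\lfloor(k-1)/q\rfloor},\qquad \sum_{k\le L}I_k\ge C-q\,(95/96)^{\lfloor L/q\rfloor}.
\]
\end{lemma}
\begin{proof}
The $\mu_k$ form a martingale of probability vectors, so $X$ has law $\mu_k$ given $\theta_1,\dots,\theta_k$. Learning $\theta_k$ therefore multiplies the probability of $Y=y$ by $1+h\cos\theta_k$, where $h$ is the average of $g_k(x)$ with weights $\mu_{k-1}(x)W(y|x)$. This proves the first claim.

The function $F(z)=\sqrt{z(1-z)}$ is concave, so $\E F(\mu_k(x))$ does not increase with $k$. Suppose $x=x_k$ and let $z=\mu_{k-1}(x)$. The step multiplies $z$ by $\alpha=1+\frac{1-z}2\cos\theta_k$ and $1-z$ by $\beta=1-\frac z2\cos\theta_k$. Both factors have mean $1$ and are at most $3/2$, and $\alpha-\beta=\frac12\cos\theta_k$. Hence
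\[
\E\sqrt{\alpha\beta}=1-\tfrac12\E(\sqrt\alpha-\sqrt\beta)^2\le 95/96 .
\]
Since $-z\log z\le F(z)$, we get $H(X|\theta_1,\dots,\theta_k)\le q(95/96)^{\lfloor k/q\rfloor}$. Both bounds now follow from the chain rule.
\end{proof}

\noindent{\bf Parameters.}
Until Section~\ref{sec:main} we work with $N$ uses of one phase channel of information $I$, and we aim at error probability $e^{-\Lambda}$. Put
\[
n_0=12NI/\pi^2\le N,\qquad \delta=\sqrt{\Lambda/n_0},\qquad n=(1-K\delta)n_0 .
\]
Here $K$ is a large absolute constant, fixed in Lemma~\ref{lem:rows}. We assume
\begin{equation}\label{eq:cond}
\delta\le\delta_0,\qquad \Lambda\ge\delta^{-16}\log N,
\end{equation}
where $\delta_0$ is small enough in terms of $K$. Until $K$ is fixed, no implied constant depends on it. Note that $\Lambda\asymp\delta^2n$. An event has \emph{overwhelming probability} if it fails with probability at most $e^{-5\Lambda}$.

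\medskip\noindent{\bf The frequencies.}
Let $J(u)=\E\bigl(1-\sqrt{1-h^2e^{-u}}\bigr)$, where $h=h(o)$ and $o$ has law $p$. Since
\[
\frac1{2\pi}\int_0^{2\pi}\frac{z^2\sin^2\theta}{1+z\cos\theta}\,d\theta=1-\sqrt{1-z^2},
\]
$J(u)$ is the average Fisher information of the channel when its phase is blurred by Gaussian noise of variance $u$. The blurred density $1+he^{-u/2}\cos\theta$ solves the heat equation. The blurred channel's information therefore has derivative $-J(u)/2$, and $\int_0^\infty J=2I$.

\begin{lemma}\label{lem:freq}
We have $N\E h^2\asymp n$. There are an absolute constant $c_1>0$ and a random variable $t\ge1/4$ such that, for all $\rho>0$,
\[
N\,\E[tJ(t\rho)]\ge n\bigl(f(\rho)+c_1K\delta\,m(\rho)\bigr),\qquad
\E[t^2e^{-t\rho}]\lesssim|f'(\rho)|+K\delta(1+1/\rho)\,m(\rho).
\]
\end{lemma}
\begin{proof}
Expand $J(u)=\sum_{r\ge1}(\alpha_r/r)e^{-ru}$. Then $\alpha_1=\E h^2/2$ and $0\le\alpha_r\le4^{1-r}\alpha_1$. Define $\beta_1,\beta_2,\dots$ by
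\[
\sum_{t|k}\beta_t\,\alpha_{k/t}=\alpha_1\qquad(k\ge1).
\]
Since $\sum_{r\ge2}\alpha_r\le\alpha_1/3$, induction gives $2/3\le\beta_t\le1$. Let $Z=\sum_t\beta_t/t^2$. Under the law $\Omega(t)=\beta_t/(Zt^2)$ we get exactly
\[
\E_\Omega[tJ(t\rho)]=(\alpha_1/Z)\,f(\rho).
\]
Integrating over $\rho$ gives $N\alpha_1/Z=n_0$, which proves the first claim.

Let $\Omega'$ be the law on $\{\frac14,\frac24,\frac34,\dots\}$ proportional to $t^{-5/4}$, and draw $t$ from $(1-K\delta)\Omega+K\delta\,\Omega'$. The two bounds follow from $J(u)\ge\alpha_1e^{-u}$ and from
\[
\E_{\Omega'}[te^{-t\rho}]\asymp m(\rho),\qquad \E_{\Omega'}[t^2e^{-t\rho}]\lesssim(1+1/\rho)m(\rho),\qquad \sum_{t\ge1}e^{-t\rho}=|f'(\rho)|.\qedhere
\]
\end{proof}

\noindent{\bf The message coordinates.}
These are the points $(k_i,\lambda_i)$ of a Poisson process with intensity
\[
\frac{n}{4\pi k^2}\cosh(\lambda/2)\,d\lambda,\qquad k\in\{1,\dots,\lfloor1/\delta\rfloor\},\quad|\lambda|\le4\log(1/\delta).
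\]
Their expected number is $O(n\delta^{-2})$. We call $k_i$ the \emph{type} of $i$. Coordinate $i$ carries an independent \emph{label} $B_i\in\{0,1\}$ of log-odds $\lambda_i$, and has the value $x_i=a_iB_i$, where $a_i=\sqrt{8k_i/n}$. We write $[F]$ for the expectation of $\sum_iF_i$. A subscript restricts the sum.

\begin{lemma}\label{lem:pop}
Fix a vector $b$ and put $\sigma=\|b\|^2/n$. Let $p_i^*$ be the posterior probability of $B_i=1$ given the observations $Z_l=b_lx+\xi_l$, where the $\xi_l$ are independent standard Gaussian vectors. Let $\xi=\sum_l\gamma_l\xi_l$ for a unit vector $\gamma$. For each type $k$,
\[
\frac{e^{-k\sigma}-O(\delta^2)}k\le[a^2p^*(1-p^*)]_k\le\frac{e^{-k\sigma}}k,\qquad
[a^2\xi^2p^*(1-p^*)]_k\le\frac{(1+2k\sigma)e^{-k\sigma}}k .
\]
If $\Pr(B_i)$ is the prior probability of the label of $i$, then $[-\log\Pr(B)]\ge\pi^2n/12-O(\delta n)$ and $[\log^2\Pr(B)]\lesssim n$.
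\end{lemma}
\begin{proof}
First let $\lambda$ range over $\mathbb R$, and put $d=n/(8\pi k^2)$. The points with label $1$ and label $0$ have intensities $de^{\pm\lambda/2}$. Their posterior log-odds are $\lambda\pm4k\sigma+a\sum_lb_l\xi_l$. We have $\int e^{\lambda/2}/(4\cosh^2(\lambda/2))\,d\lambda=\pi/2$. So for fixed noise, the integral of $p^*(1-p^*)$ over the points with a given label is
\[
\frac{\pi d}2\exp\Bigl(-2k\sigma\mp\frac a2\sum_lb_l\xi_l\Bigr).
\]
The Gaussian term has variance $2k\sigma$. Averaging over it, adding the two labels and multiplying by $a^2$ gives $e^{-k\sigma}/k$. The exponential weight shifts $(\xi_l)_l$ by a vector of squared norm $2k\sigma$, which gives the second bound. Truncating $\lambda$ removes at most the prior variance of the discarded points, which is $O(\delta^2/k)$.

The entropy of type $k$ is $2d\int e^{\lambda/2}\log(1+e^{-\lambda})\,d\lambda=n/(2k^2)$, and its second moment is $O(n/k^2)$. The truncations of $k$ and $\lambda$ lose $O(\delta n)$.
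\end{proof}

Thus the entropy is close to $NI$. By Lemmas~\ref{lem:freq} and~\ref{lem:pop}, both transfer curves are essentially the involution $f$.

\medskip\noindent{\bf Pilots and side information.}
We use the following consequence of \cite{SS}.
\begin{quote}
$(*)$ For $1\le E\le M$, there is a binary parity-check matrix with $M$ columns and $O(E\log(2M/E))$ rows, such that any word is recovered in polynomial time from its syndrome and a copy with at most $E$ errors.
\end{quote}
It comes from the flipping algorithm on a random bipartite graph of left degree $O(\log(2M/E))$, in which sets of at most $2E$ left vertices expand by more than $3/4$ of the degree.

For a power of two $\kappa\le1/\delta$, the \emph{octave} $\kappa$ consists of the coordinates with $\kappa\le k_i<2\kappa$. Give each coordinate an independent uniform mark in $[0,1]$. The \emph{pilots of level $\ell$} in the octave are those whose mark is at most
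\[
\eta_{\kappa,\ell}=\min\bigl(1,\ \delta\kappa^{1/2}e^{7\ell/8}\bigr).
\]
Here $\ell$ runs from $0$ to the first level at which $\eta_{\kappa,\ell}=1$. For each $\kappa$, $\ell$ and integer $y$, consider the pilots with $\lfloor\lambda_i\rfloor=y$. The side information contains a syndrome of their labels that corrects
\begin{equation}\label{eq:tol}
\Bigl\lceil c_2\bigl(\eta_{\kappa,\ell}\,n\kappa^{-1}e^{-15\ell/16-|y|/32}+\Lambda\bigr)\Bigr\rceil
\end{equation}
errors, where $c_2$ is a large absolute constant. If there are fewer pilots than this, it contains their labels. With overwhelming probability their number is $O(\eta_{\kappa,\ell}n\kappa^{-1}e^{|y|/2}+\Lambda)$. By $(*)$ the total number of side bits is then
\[
\lesssim\sum_{\kappa,\ell,y}\bigl(\delta n\kappa^{-1/2}e^{-\ell/16-|y|/32}+\Lambda\bigr)(1+\ell+|y|)\lesssim\delta n+\Lambda\log^4(1/\delta)\lesssim\delta n .
\]

\noindent{\bf Encoding.}
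We append to $x$ some known coordinates called \emph{probes}. There is one with value $\sqrt{\delta2^r}$ for each integer $r$ such that $\delta^{1/2}\le2^r\le\delta^{-1}$. We also append $T=O(\delta^{-7}\log^2(1/\delta))$ \emph{spare coordinates}, on which $x=0$.

Let $A$ be a standard Gaussian matrix with one column per coordinate and $N+T$ rows. Draw independent frequencies $t_j$ as in Lemma~\ref{lem:freq} and independent uniform dithers $\phi_j$. For $j\le N$ we transmit
\[
\theta_j=\phi_j+\sqrt{t_j}\,(Ax)_j ,
\]
and we write $h_j=h(o_j)$. The last $T$ rows are \emph{spare}. They are not transmitted, and we set $h_j=0$ on them.

Messages are mapped to labels by arithmetic coding. Partition $[0,1)$ lexicographically into intervals whose lengths are the probabilities of the label sequences. Message $w\in\{1,\dots,M\}$ selects the interval containing $w/M+\omega_0$ modulo $1$, where $\omega_0$ is uniform and part of the code. The labels then have exactly their prior law. They determine $w$ if their probability is at most $1/M$. By Lemma~\ref{lem:pop} and the lower tail bound recalled below, this has overwhelming probability for some $M$ with
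\begin{equation}\label{eq:rate}
\log M=NI-O(K\delta n).
\end{equation}

\section{Soft decoding with coefficients fitted on the pilots}\label{sec:dec}

\paragraph{The decoder.}
The decoder works in rounds, each with a parameter $s$. It starts at $s=\delta/3$ and replaces $s$ by $s+\delta\,m(f(s))$ after each round. The last round is the first one with $\eta_{1,\lfloor s\rfloor}=1$. By \eqref{eq:fm} there are $O(1/\delta)$ rounds and each increment is at most $1$. In every round but the last,
\begin{equation}\label{eq:range}
e^{-s}\gtrsim\delta^{8/7},\qquad \mu:=\delta\,m(s)\lesssim\delta^{1/7}e^{-s}.
\end{equation}
The \emph{active} probe $*$ is the one with $\mu\le x_*^2<2\mu$.

The decoder produces estimates $\hx^{(1)},\hx^{(2)},\dots$ of $x$, which span a space $V$. It also produces score vectors indexed by the rows, which span a space $U$ with Gram--Schmidt basis $u_1,u_2,\dots$. The scores are built from
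\[
\psi_j(\omega,\rho)=\frac{\partial}{\partial\omega}\log\Bigl(1+h_je^{-t_j\rho/2}\cos(\phi_j+\sqrt{t_j}\,\omega)\Bigr).
\]
A round has three steps.

\begin{itemize}
\item[\bf Step 1.] Consider an octave $\kappa$ whose labels are not all known. To \emph{fit at level $\ell$} is to choose probabilities $p_i$ on the octave of the form
\begin{equation}\label{eq:fit}
\log\frac{p_i}{1-p_i}=\lambda_i+a_i\Bigl(\sum_l\beta_l(A^{\sf T}u_l)_i+\sum_r\beta'_r\hx^{(r)}_i+\beta''a_i\Bigr)
\end{equation}
that maximize, up to an additive $1$, the log-likelihood of the labels of the pilots of level $\ell$. The coefficients range over $[-N^{c_3},N^{c_3}]$, for a large absolute $c_3$, and are rounded to a grid of mesh $N^{-O(1)}$. This is a concave maximization, which the ellipsoid method solves in polynomial time.

The labels of level $0$ are decoded from their syndromes and the signs of the $\lambda_i$. The decoder then alternately fits at level $\ell$ and decodes level $\ell+1$ from the rounded $p_i$. It stops when it has fitted at level $\lfloor\kappa s\rfloor$ or knows all labels of the octave. In the first case the octave is \emph{open}, and in the second it is \emph{closed}. In the last round all octaves are closed and decoding ends.

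\item[\bf Step 2.] Form a new estimate $\hx$ and add it to $V$. It equals $a_ip_i$ on the open octaves. It equals $x_i$ on the closed octaves and on the probes larger than the active one. It equals $1/N$ on one new spare coordinate and $0$ elsewhere.

\item[\bf Step 3.] For every pair $(\rho',\tau)$ of multiples of $\delta^3$ in $(0,2\log(1/\delta)]$, compute
\begin{equation}\label{eq:omega}
\omega=A\hx-\frac{\tau}{x_*}\sum_l(A^{\sf T}u_l)_*\,u_l
\end{equation}
and the score vector $(\psi_j(\omega_j,\rho'))_j$. Give each score vector the entry $1/N$ on its own new spare row. Then add all of them to $U$.
\end{itemize}

\paragraph{What does the decoder see?}
There are at most $e^{\Lambda}$ possible sequences of fitted coefficients. We fix one, and study the run that uses these coefficients and gives the closed octaves their true labels. We take a union bound over the sequences at the end. In such a run, each new vector depends on $A$ only through $Ax$ and the earlier products with $A$ and $A^{\sf T}$.

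Let $v_0,v_1,\dots$ be the Gram--Schmidt basis of $x,\hx^{(1)},\hx^{(2)},\dots$. These vectors are independent because of the spare coordinates and of the smallest probe, on which all estimates vanish.

\begin{lemma}\label{lem:gauss}
There are standard Gaussian vectors $\zeta_r$ and $\xi_l$, and a standard Gaussian matrix $\Gamma$, such that $\zeta_0=Av_0$ and, at any time,
\[
Av_r=\zeta_r+\sum_l\bigl(\ip{\xi_l}{v_r}-\Gamma_{lr}\bigr)u_l,\qquad
A^{\sf T}u_l=\xi_l+\sum_r\bigl(\ip{\zeta_r}{u_l}-\Gamma_{lr}\bigr)v_r .
\]
The terms that involve a vector created later than the one on the left vanish. Given the dimensions, the $\zeta_r$ and $\xi_l$ are independent of each other and of all the original randomness other than $A$, including the channel noise.
\end{lemma}
\begin{proof}
By induction, given the past, the part of $A$ between $(V+\mathbb Rx)^\perp$ and $U^\perp$ is standard Gaussian. When $v_r$ is created, put $\zeta_r=P_{U^\perp}Av_r+\sum_l\Gamma_{lr}u_l$ with fresh variables $\Gamma_{lr}$. This vector is standard Gaussian given the past. Define $\xi_l$ symmetrically when $u_l$ is created.

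Suppose $u_l$ is older than $v_r$. Then $\ip{\zeta_r}{u_l}=\Gamma_{lr}$. Also $\ip{u_l}{Av_r}=\ip{\xi_l}{v_r}$, because $A^{\sf T}u_l-\xi_l$ lies in the span of older $v$'s. The other case is symmetric, and both formulas follow.
\end{proof}

For $v\in V+\mathbb Rx$, write $\zeta(v)=\sum_r\ip v{v_r}\zeta_r$ and $(\Gamma v)_l=\sum_r\Gamma_{lr}\ip v{v_r}$. The lemma has three consequences. First, there are numbers $b_l$ such that
\begin{equation}\label{eq:Z}
A^{\sf T}u_l=b_lx+\xi_l+(\text{a combination of earlier estimates}).
\end{equation}
We measure progress by $\sigma=\|b\|^2/n$, which never decreases. Second, if $w\in V+\mathbb Rx$ is orthogonal to $V$ and $\ip wx=1$, then
\begin{equation}\label{eq:b}
b_l=\ip{\zeta(w)}{u_l}-(\Gamma w)_l .
\end{equation}
Third, since $Ax=\zeta(x)$, the error $z=x-\hx$ satisfies
\begin{equation}\label{eq:Ax}
A\hx=\zeta(\hx)-\sum_l\bigl(\ip{\xi_l}z-(\Gamma z)_l\bigr)u_l .
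\end{equation}
The matrix $\Gamma$ and the restrictions of the $\xi_l$ to the probes and spare coordinates have $O(T^2)\le\Lambda$ entries in all. With overwhelming probability the sum of their squares is $O(\Lambda)$.

\paragraph{Uniform concentration.}
With overwhelming probability there are at most $N^2$ coordinates, and all entries of $A$, $\zeta_r$, $\xi_l$ and $\Gamma$ are at most $N$ in absolute value. The coefficients in \eqref{eq:Z} are then $N^{O(1)}$, because they can be read on the spare coordinates and the smallest probe. The exponent does not depend on $c_3$. By \eqref{eq:omega} and \eqref{eq:Ax}, each $\omega$ is $\zeta(\hx)$ plus a combination of earlier scores. These coefficients can be read on the spare rows and are also $N^{O(1)}$.

Call \emph{parameter} the list of all these coefficients, the fitted ones, the vector $b$, and the coordinates of the estimates and of $P_Vx$ in the basis $(v_r)$. For a fixed parameter the following holds.
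\begin{itemize}
\item On an open octave, $p_i$ is a fixed function of $k_i$, $\lambda_i$ and the observations $b_lx_i+\xi_l(i)$. The message coordinates with their labels, marks and noises form a Poisson process.
\item On row $j$, every score is a fixed function of $t_j,\phi_j,h_j$ and $(\zeta(v)_j)_{v\in V}$. The rows are independent given $x$.
\end{itemize}
The parameter has $O(T^2)$ entries of size $N^{O(1)}$. The functions above are computed by a recursion of depth $O(1/\delta)$, each level of which is $N^{O(1)}$-Lipschitz. Hence the set of possible parameters has a net of size $\exp(O(T^2\delta^{-1}\log N))\le e^\Lambda$ on whose cells the sums used below, and their expectations, vary by at most $N^{-20}$. The same is true if we adjoin $O(T)$ further bounded entries, such as a unit vector $\gamma$.

So a bound on such a sum that has overwhelming probability for each fixed parameter holds for all parameters at once, up to a negligible error, except with probability $O(e^{-4\Lambda})$. In particular it holds for the random parameter of the run. \emph{All expectations below are computed at a fixed parameter and then evaluated at that of the run.}

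We use three standard tail bounds, each valid with overwhelming probability. A Poisson or independent sum with terms bounded by $c$ and total second moment $v$ deviates from its mean by $O(\sqrt{\Lambda v}+\Lambda c)$. If the terms are nonnegative, the lower deviation is $O(\sqrt{\Lambda v})$ without any bound on them. If the $g_j$ are independent standard Gaussians and $c_j\ge0$, then $\sum c_jg_j^2\lesssim\sum c_j+\Lambda\max c_j$.

\section{Progress made in one round}

We assume that all the events of Section~\ref{sec:dec} hold, including the instances of uniform concentration invoked below. Call a round \emph{on schedule} if it is the first one or if $\sigma\ge s$ at its start. In both cases $e^{-k\sigma}\le2e^{-ks}$ for every type $k$.

\subsection{The coordinates}

Let $b$ and $p^*$ refer to the start of the round, and let $V$ include the new estimate $\hx$. Put
\[
z=x-\hx,\qquad\rho=\|x-P_Vx\|^2,\qquad\bar\rho=[a^2p^*(1-p^*)]_{\rm open}.
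\]
By Lemma~\ref{lem:pop}, $\bar\rho\le f(s)$ in a round on schedule. For the first round this uses $\sum_{k\le1/\delta}1/k\le\log(3/\delta)\le f(s)$.

\begin{lemma}\label{lem:coord}
In a round on schedule, all syndromes are decoded correctly. If it is not the last round, then
\begin{gather}
\bar\rho-O(\mu)\le\rho\le\|z\|^2\le\bar\rho+O(\mu),\label{eq:mse}\\
\sum_l\bigl(\ip{\xi_l}z+\bar\rho\,b_l\bigr)^2\lesssim n\delta\,e^{-5s/4}.\label{eq:ons}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Quality of a fit.} Consider a fit in octave $\kappa$ with pilot fraction $\eta$. Put
\[
\Delta^2=(\sqrt p-\sqrt{p^*})^2+(\sqrt{1-p}-\sqrt{1-p^*})^2,\qquad H=[\Delta^2]_\kappa,
\]
where the subscript $\kappa$ denotes the octave. Let $\mathcal L$ be the likelihood ratio of $p$ to $p^*$ on the pilots. For a fixed parameter, the exponential formula for Poisson processes gives $\E\sqrt{\mathcal L}=e^{-\eta H/2}$. By Markov's inequality, $\log\mathcal L\le-\eta H+O(\Lambda)$.

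By \eqref{eq:Z}, $p^*$ is itself of the form \eqref{eq:fit}, with admissible coefficients if $c_3$ is large. So the fit has $\log\mathcal L\ge-1$, and
\begin{equation}\label{eq:H}
H\lesssim\Lambda/\eta .
\end{equation}
Since $p$ is a function of the observations and $|p-p^*|\le\Delta$, we also have, conditionally on the observations,
\begin{equation}\label{eq:pyth}
\E(B-p)^2=p^*(1-p^*)+(p-p^*)^2\le p^*(1-p^*)+\Delta^2 .
\end{equation}

\emph{The syndromes.} Suppose level $\ell\ge1$ is decoded from a fit at level $\ell-1$. Then $\ell\le\kappa s$, so this is not the first round and $\sigma\ge s$. On the part of the octave with $\lfloor\lambda\rfloor=y$, Lemma~\ref{lem:pop} and the prior variance give
\[
[p^*(1-p^*)]\lesssim\frac n\kappa\min(e^{-\ell},e^{-|y|/2})\le\frac n\kappa e^{-15\ell/16-|y|/32}.
\]
The number of wrongly rounded pilots is $O(\sum(B_i-p_i)^2)$. We have $\eta_{\kappa,\ell}H\lesssim\Lambda$ by \eqref{eq:H}. So \eqref{eq:pyth} and concentration bound this number by \eqref{eq:tol} when $c_2$ is large. Level $0$ is the same, with the prior in place of $p$.

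\emph{Proof of \eqref{eq:mse}.} In an open octave the final fit has $\delta\kappa^{1/2}e^{7\kappa s/8}\lesssim\eta<1$. Therefore
\begin{equation}\label{eq:Hk}
H_\kappa\lesssim n\delta\kappa^{-1/2}e^{-7\kappa s/8},\qquad\delta^2\kappa\lesssim\delta\kappa^{1/2}e^{-7\kappa s/8}.
\end{equation}
On the octave $a_i^2\le16\kappa/n$, and $\rho_\kappa:=[a^2p^*(1-p^*)]_\kappa\le2e^{-\kappa s}$. By \eqref{eq:pyth} and concentration, the contribution of the octave to $\|z\|^2$ exceeds $\rho_\kappa$ by at most
\[
O\bigl(\kappa H_\kappa/n+\delta\sqrt{\kappa\rho_\kappa}+\delta^2\kappa\bigr)\lesssim\delta\kappa^{1/2}e^{-\kappa s/2}.
\]
The sum over powers of two is $O(\mu)$. The probes contribute at most $4\mu$. This proves the upper bound.

For the lower bound, $P_Vx$ is a combination of estimates with coefficients $N^{O(1)}$. Clipping its entries to $[0,a_i]$ only reduces the error. The clipped vector is a function of the observations, so its expected error on the octave is at least $\rho_\kappa$. Its actual error is thus at least $\rho_\kappa-O(\delta\sqrt{\kappa\rho_\kappa}+\delta^2\kappa)$, and we sum as before.

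\emph{Proof of \eqref{eq:ons}.} Let $\gamma$ be a unit vector, $\xi=\sum_l\gamma_l\xi_l$ and $R=\log(1/\delta)$. We must show that $\ip\xi z+\bar\rho\ip\gamma b$ is $O(\sqrt{n\delta}\,e^{-5s/8})$.

The variable $\xi_i+\ip\gamma bx_i$ is observed, so it is uncorrelated with $x_i-a_ip_i^*$. Hence
\[
[\xi(x-ap^*)]_{\rm open}=-\bar\rho\ip\gamma b .
\]
Next, $|p-p^*|\le3\Delta\sqrt{p^*(1-p^*)}+\Delta^2$. Apply Cauchy--Schwarz and Lemma~\ref{lem:pop} to the first term, and split the second at $|\xi|=R$. This gives
\[
[a|\xi|\,|p-p^*|]_\kappa\lesssim\sqrt{e^{-\kappa s/2}H_\kappa}+\sqrt{\kappa/n}\,\bigl(RH_\kappa+n\delta^{-2}e^{-R^2/4}\bigr).
\]
By \eqref{eq:Hk} and \eqref{eq:range}, the sum over the $O(R)$ open octaves is $O(\sqrt{n\delta}\,e^{-5s/8})$.

It remains to bound the fluctuation. We have $|z_i|\le\sqrt{8/(\delta n)}$ and $[z^2]_{\rm open}\lesssim f(s)+\mu\lesssim Re^{-s}$. The terms with $|\xi_i|\le R$ therefore deviate by
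\[
O\bigl(\sqrt{\Lambda R^3e^{-s}}+\Lambda R/\sqrt{\delta n}\bigr).
\]
The other terms and their expectation total $O(\Lambda/\sqrt{\delta n})$. This follows from the exponential Markov inequality, as $[(e^{|\xi|}-1)\mathbf 1_{|\xi|>R}]\le\Lambda$. The probes and spare coordinates contribute $O(\sqrt\Lambda\,\|z\|)$. By \eqref{eq:range}, each of these quantities is $O(\sqrt{n\delta}\,e^{-5s/8})$.
\end{proof}

\subsection{The rows}

\begin{lemma}\label{lem:rows}
If $K$ is large enough, a round that follows a round on schedule is on schedule.
\end{lemma}

\begin{proof}
We must show that $\sigma\ge s+\delta m(f(s))$ at the end of a round on schedule. We may assume $\sigma\le s+1$ at its start. The octave $1$ is open, so $\bar\rho\gtrsim e^{-s}$ by Lemma~\ref{lem:pop}. Then \eqref{eq:range} and \eqref{eq:mse} give
\begin{equation}\label{eq:rho}
\delta^{8/7}\lesssim e^{-s}\lesssim\rho\le f(s)+O(\mu),\qquad e^{-\rho}\gtrsim\delta,\qquad\mu\lesssim\delta^{1/7}\min(1,\rho).
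\end{equation}
For small $\delta_0$ it follows that $K\delta(1+1/\rho)$ is at most $m(\rho)$ and at most $1/m(s)$. We also have $|f'(\rho)|\lesssim m(\rho)^2$ and $f(\rho)/\rho\lesssim m(\rho)^2$. Lemma~\ref{lem:freq} therefore yields
\begin{equation}\label{eq:t2}
\E[t^2e^{-t\rho}]\lesssim m(\rho)^2,\qquad\mu\,\E[t^2e^{-t\rho}]\lesssim\mu|f'(\rho)|+\delta m(\rho).
\end{equation}

\emph{A good candidate.} Let $\omega$ and $\hat\psi$ be the vectors of Step 3 for a pair with $0\le\rho'-\rho\le\delta^3$ and $|\tau-\bar\rho|\le\delta^3$. All estimates so far vanish on the active probe, so $(A^{\sf T}u_l)_*=b_lx_*+\xi_l(*)$. By \eqref{eq:omega} and \eqref{eq:Ax},
\[
\omega-\zeta(\hx)=-\sum_l\Bigl(\ip{\xi_l}z+\tau b_l-(\Gamma z)_l+\tau\xi_l(*)/x_*\Bigr)u_l .
\]
Using \eqref{eq:ons} and $f(s)^2/m(s)\lesssim e^{-5s/4}$, we obtain
\begin{equation}\label{eq:cont}
\|\omega-\zeta(\hx)\|^2\lesssim n\delta e^{-5s/4}+\delta^6\|b\|^2+\Lambda\|z\|^2+\tau^2\Lambda/\mu\lesssim n\delta\min(1,\rho)^{5/4}.
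\end{equation}

\emph{The ideal score.} Put $w=(x-P_Vx)/\rho$, $G=\zeta(w)$ and $\psi^*_j=\psi_j(\zeta(P_Vx)_j,\rho)$. Then
\[
\theta_j=\phi_j+\sqrt{t_j}\,\bigl(\zeta(P_Vx)_j+\rho G_j\bigr).
\]
Fix the parameter and condition on $t_j,\phi_j,h_j$ and $(\zeta(v)_j)_{v\in V}$. The law of $G_j$ is $\mathcal N(0,1/\rho)$ reweighted by $1+h_j\cos\theta_j\in[\frac12,\frac32]$. Gaussian integration by parts shows that its mean is $\psi_j^*$. Also, $G_j-\psi^*_j$ is sub-Gaussian with variance proxy $O(1/\rho)$. The conditioning determines $\hat\psi$, so
\[
|\ip{G-\psi^*}{\hat\psi}|\lesssim\sqrt{\Lambda/\rho}\,\|\hat\psi\| .
\]
At the end of the round $\hat\psi\in U$, and \eqref{eq:b} gives
\begin{equation}\label{eq:blow}
\|b\|\ge\|P_UG\|-O(\sqrt{\Lambda/\rho})\ge\frac{\ip{\psi^*}{\hat\psi}}{\|\hat\psi\|}-O(\sqrt{\Lambda/\rho}).
\end{equation}

Because the dither is uniform, $h_j$ is independent of $t_j$ and of the $\zeta_r$, and $\E\|\psi^*\|^2=N\E[tJ(t\rho)]$. Moreover $|\psi_j^*|\le2\sqrt{t_j}|h_j|e^{-t_j\rho/2}$. So $\sum_j\E(\psi_j^*)^4\lesssim n\,m(\rho)^2$ by \eqref{eq:t2}. Lemma~\ref{lem:freq} and the lower tail bound give
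\begin{equation}\label{eq:fisher}
\|\psi^*\|^2\ge n\bigl(f(\rho)+(c_1K-O(1))\,\delta m(\rho)\bigr).
\end{equation}

\emph{Distance to the ideal score.} Let $D_j=t_j|h_j|e^{-t_j\rho/2}$. Since $t_j\ge1/4$, we have $D_j^2\lesssim(1+\rho^{-2})e^{-\rho/4}$. Differentiating $\psi_j$ in both arguments shows that, apart from the spare entry,
\[
|\hat\psi_j-\psi^*_j|\lesssim D_j|\omega_j-\zeta(\hx)_j|+D_j|\zeta(\hx-P_Vx)_j|+\delta^3\rho^{-3/2}|h_j| .
\]
We sum the squares of the three terms.
\begin{itemize}
\item The first gives $O(n\delta m(\rho))$ by \eqref{eq:cont}.
\item By \eqref{eq:mse}, $\|\hx-P_Vx\|^2=\|z\|^2-\rho\lesssim\mu$. The second term therefore gives
\[
O\bigl(\mu\,n\,\E[t^2e^{-t\rho}]+\mu\Lambda(1+\rho^{-2})e^{-\rho/4}\bigr)\lesssim n\mu|f'(\rho)|+n\delta m(\rho),
\]
by concentration, \eqref{eq:rho} and \eqref{eq:t2}.
\item Since $\sum_jh_j^2\lesssim n$, the third gives $O(n\delta^6\rho^{-3})\lesssim n\delta m(\rho)$.
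\end{itemize}
With \eqref{eq:fisher} this proves $\|\psi^*\|^2-\|\hat\psi-\psi^*\|^2\ge nQ$, where
\[
Q=f(\rho)-O(\mu|f'(\rho)|)+(c_1K-O(1))\,\delta m(\rho).
\]
For large $K$ we have $0<Q\lesssim\rho\,m(\rho)^2$.

\emph{Conclusion.} We have $2\ip{\psi^*}{\hat\psi}\ge\|\hat\psi\|^2+nQ\ge2\|\hat\psi\|\sqrt{nQ}$. So \eqref{eq:blow} gives
\[
\sigma\ge Q-O(\delta\sqrt{Q/\rho})\ge Q-O(\delta m(\rho)).
\]
Since $\mu$ is much smaller than $\min(1,\rho)$, the function $f'$ changes by a bounded factor on $[\rho,\rho+O(\mu)]$. Using \eqref{eq:rho}, then convexity and \eqref{eq:fm}, we get
\[
f(\rho)-O(\mu|f'(\rho)|)\ge f(\rho+O(\mu))\ge f\bigl(f(s)+O(\mu)\bigr)\ge s-O\bigl(\delta m(f(s))\bigr).
\]
Likewise $m(\rho)\ge m(f(s)+O(\mu))\gtrsim m(f(s))$. Hence
\[
\sigma\ge s+\bigl(\Omega(K)-O(1)\bigr)\,\delta m(f(s)),
\]
and it suffices to take $K$ large.
\end{proof}

\begin{proposition}\label{pr:phase}
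Assume \eqref{eq:cond}. The random code above carries $NI-O(\sqrt{\Lambda NI})$ nats over $N$ uses of the phase channel, with $O(\sqrt{\Lambda NI})$ noiseless side bits. For every message, the inputs are independent and uniform, and the error probability is at most $e^{-\Lambda}$.
\end{proposition}
\begin{proof}
The sizes were computed in Section 2, since $\delta n\asymp\sqrt{\Lambda NI}$. The dithers make the inputs independent and uniform. We have used at most $e^\Lambda$ families of events, each over a net of size $e^\Lambda$ and for $e^\Lambda$ sequences of coefficients. All of them hold except with probability $e^{-\Lambda}$. Lemmas~\ref{lem:coord} and~\ref{lem:rows} then show by induction that every round is on schedule and every syndrome is decoded correctly. The last round recovers all labels, and hence the message.
\end{proof}

\section{Attaining the capacity with a quadratic exponent}\label{sec:main}

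\begin{theorem}\label{th:main}
Let $W$ be a discrete memoryless channel of capacity $C>0$. There is $c>0$ such that, for every $\eps\in(0,C)$ and every $N\ge(c\eps)^{-20}$, there is a code of length $N$ and rate at least $C-\eps$ whose error probability for a uniform message satisfies
\[
P_e\le e^{-c\eps^2N}.
\]
The code has a description of $N^{O(1)}$ bits, from which encoding and decoding take deterministic time $N^{O(1)}$. The degrees of these polynomials are absolute constants.
\end{theorem}

\noindent{\em Remarks:}
\begin{itemize}
\item If $V_W>0$, the order $\eps^2N$ cannot be improved by any code as $\eps\to0$ with $\eps^2N\to\infty$ \cite[Theorem 2.2]{AW}.
\item Taking $\eps=N^{-\rho}$ with $\rho<1/20$ gives $P_e\le\exp(-cN^{1-2\rho})$. This lies on the line $\pi+2\rho=1$ that bounds the region of \cite{WD}. Their codes are faster to decode, and they also cover $1/20\le\rho<1/2$ strictly below that line.
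\end{itemize}

\noindent{\bf Proof of Theorem \ref{th:main}.}
Put $\Lambda=c_0\eps^2N$, where $c_0$ is small in terms of $W$. We reserve $O(\sqrt{\Lambda N})$ channel uses for side information, and let $N'\ge N/2$ be the number of remaining uses. By Lemma~\ref{lem:layers}, some $L=O(1+|\log\eps|)$ satisfies
\[
\sum_{k\le L}I_k\ge C-\eps/2,\qquad\sum_{k\le L}\sqrt{I_k}=O(1).
\]

We encode each layer independently by Proposition~\ref{pr:phase}, with length $N'$. Every layer has $\delta^2\ge c_0\eps^2$. So the second condition in \eqref{eq:cond} follows from $N/\log N\ge(c_0\eps^2)^{-9}$, which holds if $c$ is small. A layer with $\delta>\delta_0$ carries no message and sends only its dithers. This loses $N'I_k\lesssim\sqrt{\Lambda NI_k}$ nats. At each position we form $\mu_L$ from the $L$ phases and draw the channel input from it, using a uniform number that is part of the code. The rate is at least
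\[
C-\eps/2-O\bigl(\sqrt{\Lambda/N}\bigr)\Bigl(1+\sum_k\sqrt{I_k}\Bigr)\ge C-\eps .
\]

The side information has $O(\sqrt{\Lambda N})$ bits in all, and we pad it to length $\Theta(\sqrt{\Lambda N})$. By $(*)$ there is a binary code of rate at least $1/2$ that corrects a constant fraction of errors in polynomial time. We use this code and repeat each bit a constant number of times on two distinguishable inputs of $W$. The failure probability is $e^{-\Omega(\sqrt{\Lambda N})}\le e^{-\Lambda}$.

The layers are decoded in order, and the phases of each are recomputed from its labels. From the point of view of layer $k$, the phases of the other layers are independent and uniform. Given the correct earlier phases, it therefore faces the memoryless phase channel of Lemma~\ref{lem:layers}. The total error probability is at most $(L+1)e^{-\Lambda}$.

It remains to check that finite precision suffices. We store all real numbers to $N^3$ bits. The atypical draws excluded above count as errors, and so does a frequency above $e^{N^2}$. In the arithmetic coder and in the draw from $\mu_L$, a uniform number is compared with at most $e^{O(N^2)}$ thresholds. Rounding changes one of these comparisons with probability at most $e^{-N}$.

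In the decoder, the spare entries make the smallest singular value of the matrix of scores at least $1/N$. Each round therefore amplifies numerical errors by $N^{O(1)}$, and the vectors of the exact run are computed to within $2^{-N}$. The analysis allows any fit that is optimal up to $1$, and any rounding threshold in $[\frac13,\frac23]$. It also covers all sequences of fitted coefficients at once, so it applies unchanged. All dimensions are at most $N^{O(1)}$, and hence so is the running time.

The error probability averaged over codes and messages is thus at most $e^{-\Lambda/2}$. We fix a code that does at least as well, and take $c\le c_0/2$.\qed

\section{Conclusion}

\noindent{\bf The dependence on the gap.}
The behavior $e^{-\Omega(\eps^2N)}$ sought in \cite{MT} is compatible with complexity polynomial in $N$ and $1/\eps$, on every discrete memoryless channel. Our codes are random and nonlinear. Whether an explicit family, or an iterated $(U|U+V)$ construction, can do the same is open.

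\medskip\noindent{\bf Shorter lengths.}
The ideal statement would hold as soon as $N$ exceeds a constant times $\eps^{-2}$, and we have not proved it. The exponent $20$ comes from the size of the nets and has not been optimized. Counting more carefully is unlikely to be enough. The decoder makes about $1/\eps$ rounds, each of which adds a coefficient to be fitted, and the error term $\Lambda$ in \eqref{eq:H} has to dominate their number. This argument stops near $N=\eps^{-3}$.

\medskip\noindent{\bf The constant.}
Our $c$ is far from $1/(2V_W)$. Whether a polynomial-time decoder can reach that constant remains open.

\end{document}
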